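\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\title{A Riemann--Roch proof of Witten's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Q{{\mathbb Q}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cO{{\cal O}}
\def\ocM{{\overline{{\cal M}}}}
\def\p{{\partial}}
\def\eps{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]

\begin{document}

\maketitle

\begin{abstract}
\noindent
We deduce Witten's conjecture from the Grothendieck--Riemann--Roch formula
and the vanishing of the Chern classes of a vector bundle above its rank.
The argument needs no Hurwitz numbers, virtual classes or ribbon graphs,
and nothing from the theory of integrable hierarchies.
\end{abstract}

\section{Introduction}

Write $\ocM_{g;n}$ for the moduli stack of stable complex curves of genus~$g$
with $n$ marked points, and $\psi_i$ for the first Chern class of the
cotangent line at the $i$th point. The numbers
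$$
\langle\tau_{d_1}\dots\tau_{d_n}\rangle_g=
\int_{\ocM_{g;n}}\psi_1^{d_1}\dots\psi_n^{d_n}
$$
are zero unless $\sum d_i=3g-3+n$; we also set them to zero if $2g-2+n\le0$.
They are collected in the series
$$
F(t_0,t_1,\dots)=\sum_{g,n}\frac1{n!}\sum_{d_1,\dots,d_n}
\langle\tau_{d_1}\dots\tau_{d_n}\rangle_g\,t_{d_1}\dots t_{d_n}.
$$
Four of them will be needed:
\begin{equation}\label{four}
\langle\tau_0^3\rangle_0=\langle\tau_0^3\tau_1\rangle_0=
\langle\tau_0^4\tau_2\rangle_0=1,\qquad
\langle\tau_0\tau_1\tau_2\rangle_1=\frac1{12}.
\end{equation}
These values follow from $\ocM_{0;3}={\rm pt}$ and
$\langle\tau_1\rangle_1=1/24$ by the elementary string and dilaton
equations~\cite{W}.

Witten's conjecture~\cite{W} is the following statement:

{\it the series $U=\p^2F/\p t_0^2$ is a solution of the KdV equation}
\begin{equation}\label{KdV}
\frac{\p U}{\p t_1}=U\frac{\p U}{\p t_0}+\frac1{12}\frac{\p^3U}{\p t_0^3}.
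\end{equation}

In the presence of the string and dilaton equations, this is known to be
equivalent to the whole KdV hierarchy, and it determines all the intersection
numbers; see~\cite{W,KL}.

The existing proofs each rest on a substantial geometric theorem.
Kontsevich~\cite{K} uses the cell decomposition by ribbon graphs, on which
Yang's recent proof~\cite{Y} also depends. Mirzakhani~\cite{M} uses her
recursion for Weil--Petersson volumes. Okounkov and Pandharipande~\cite{OP},
Kazarian and Lando~\cite{KL}, and Chen, Li and Liu~\cite{CLL} combine the ELSV
formula~\cite{ELSV} with, respectively, asymptotics of Hurwitz numbers, the KP
equation, and the cut-and-join equation. Kim and Liu~\cite{KiL} work with
relative stable maps, and Alexandrov, Hern\'andez Iglesias and
Shadrin~\cite{AHS} with double ramification cycles. A proof of the general
Virasoro conjecture by derived geometry has been proposed in~\cite{LW}.

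Closest to the present paper is the short proof by Blot, Lewa\'nski and
Shadrin~\cite{BLS}. Its input is the ``master relation'' of Blot, Sauvaget and
Shadrin~\cite{BSS}, an identity among double ramification cycles, Hodge classes
and $\psi$-classes that is established by virtual localization.
By~\cite{BLS0}, it is equivalent to the relations conjectured by Buryak and
Shadrin~\cite{BS}. These are sums over rooted trees, with $m$ distinguished
points at the root, that vanish in degrees above $2g-2+m$.

Our observation is that relations of this shape can be obtained directly,
because $2g-2+m$ is the number of zeros of a differential with $m$ simple poles.
We choose a line bundle~$L$ on the universal curve and consider a virtual vector
bundle~$V$ whose fiber, for a smooth curve, can be thought of as the space of
sections of~$L$ over these zeros. It has two properties:
\begin{itemize}
\item the Chern classes of~$V$ vanish in degrees above $2g-2+m$;
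\item the generating series of their integrals are the $m$th derivatives
of~$F$, up to a change of variables that does not depend on~$m$.
\end{itemize}
The change of variables never has to be computed. After it, a dimension count
leaves only four integrals in the KdV equation, namely those in~(\ref{four}).

Both properties are proved in full in Sec.~2. We take for granted only the
standard description of the boundary divisors of $\ocM_{g;n}$
\cite[Ch.~XVII]{ACG}, the basic properties of Chow groups~\cite{V,Kr}, and the
Grothendieck--Riemann--Roch formula for the universal curve~\cite{Mu}.
Section~3 contains a numerical check and a remark on the higher flows.

Several ideas are borrowed. The bound $2g-2+m$, and the use of tree relations
with this bound to produce differential equations, come
from~\cite{BS,BSS,BLS}; the definition of~$V$ was suggested by the localization
argument of~\cite{BSS}. Getting relations by comparing Riemann--Roch with the
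rank of a bundle is the method of Mumford~\cite{Mu} and Faber~\cite{Fa}.
Twisting at separating nodes is the usual way to extend Abel--Jacobi maps to
curves of compact type. Checking the KdV equation through a substitution between
the variables $t_d$ and variables $p_a$ follows~\cite{KL}.

\section{Proof}

All classes below lie in Chow rings with rational coefficients.

\subsection{Tails and a line bundle on the universal curve}

Fix $g\ge0$, $m\ge2$, $n\ge0$ with $2g-2+m+n>0$, and positive integers
$a_1,\dots,a_n$. Put $M=\ocM_{g;m+n}$ and call the marked points
$y_1,\dots,y_m,x_1,\dots,x_n$. Let $\pi:\cC=\ocM_{g;m+n+1}\to M$ be the
universal curve, $\omega$ its relative dualizing sheaf, and $Y\subset\cC$ the
union of the sections~$y_j$.

A node is {\it separating} if it divides the curve into two parts. Such a part
is a {\it tail} if it carries none of the points~$y_j$. Two tails of the same
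curve are either nested or disjoint.

A {\it type} is a pair $T=(h,I)$ with $0\le h\le g$ and
$\emptyset\ne I\subset\{1,\dots,n\}$. We write $(h,I)\le(h',I')$ if $h\le h'$
and $I\subset I'$. A tail has type $(h,I)$ if its arithmetic genus is~$h$ and
its marked points are the $x_i$ with $i\in I$. By stability, a curve has at
most one tail of each type, and none of the types $(0,\{i\})$. We call the
latter types {\it legs}.

To each type~$T$ we attach a divisor class $\delta_T$ on~$M$ and a divisor
$D_T$ on~$\cC$. If $T$ is not a leg, then $\delta_T$ is the boundary divisor of
curves having a tail of type~$T$, and
\begin{equation}\label{pull}
\pi^*\delta_T=D_T+D'_T,
\end{equation}
where $D_T$ is swept out by this tail and $D'_T$ by the rest of the curve.
The divisors $D_T$ and $D'_T$ meet transversally along the node. Hence, on such
a curve, $\cO(D_T)$ has degree $-1$ on the component of the tail that contains
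the node, degree $+1$ on the other component through the node, and degree~$0$
on all remaining components. If $T=(0,\{i\})$ is a leg, then $D_T$ is the
section~$x_i$, and we put $\delta_T=-\psi_{x_i}$.

For $T=(h,I)$ set $a_T=\sum_{i\in I}a_i$, and define
$$
L=\cO\Bigl(\sum_Ta_TD_T\Bigr),\qquad
V=R\pi_*\bigl(L\otimes\omega(Y)\bigr)-R\pi_*L\ \in K^0(M).
$$
By the Riemann--Roch theorem, $V$ has rank $2g-2+m$.

\subsection{Vanishing of the Chern classes}

\begin{theorem}\label{van}
We have $c_k(V)=0$ for $k>2g-2+m$.
\end{theorem}

{\bf Proof.} Let $\cA$ be the space of pairs $(C,\eta)$, where $C\in M$ and
$\eta$ is a section of $\omega(Y)$ on~$C$ with residues $1,\dots,1,1-m$ at
$y_1,\dots,y_m$. No proper nonempty subset of these residues has sum zero.
The space $\cA$ is an affine bundle over~$M$, a torsor under the Hodge bundle.
Let $\cA^\circ\subset\cA$ be the open part where $\eta$ has nonzero residue at
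every nonseparating node. We show that the Chow ring of~$M$ injects into that
of~$\cA^\circ$, and that on $\cA^\circ$ the class~$V$ is represented by a vector
bundle. The theorem follows at once from these two facts.

\smallskip
{\it Injectivity.} Pull-back to an affine bundle is an isomorphism on Chow
groups. By the excision sequence, it therefore suffices to show that every cycle
on $\cA\setminus\cA^\circ$ is rationally equivalent to zero in~$\cA$. We may
assume $g>0$.

Let $\cA'$ be the pull-back of~$\cA$ along the gluing map
$M'=\ocM_{g-1;m+n+2}\to M$. The residue of~$\eta$ on the first branch of the new
node is a regular function~$\rho$ on~$\cA'$. It is affine-linear on each fiber.
It is also nonconstant on each fiber, since a connected nodal curve carries a
differential with residues $1$ and $-1$ at two given smooth points. Thus
$B=\{\rho=0\}$ is again an affine bundle over~$M'$, and its Chow groups are
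spanned by the cycles $B|_W$, for $W\subset M'$ integral and closed. But $B|_W$
is the divisor of the function~$\rho$ on $\cA'|_W$. So its class is zero
in~$\cA'$, and its push-forward is zero in~$\cA$. Finally, the map
$B\to\cA\setminus\cA^\circ$ is finite and surjective, hence surjective on
rational Chow groups.

\smallskip
{\it The vector bundle.} Let $(C,\eta)\in\cA^\circ$, and suppose that $\eta$
vanishes identically on an irreducible component~$Z$ of~$C$. Then $Z$ carries
no~$y_j$, and all nodes on~$Z$ are separating. Apply the residue theorem to the
part of~$C$ beyond one of these nodes: it shows that this part contains either
all the~$y_j$ or none. So $Z$ is attached by one node to a part containing all
the~$y_j$, and by its other nodes to tails. Let $b$ be the sum of the $a_i$ over
the points $x_i$ lying on~$Z$ or on these tails. The first node contributes $-b$
to $\deg L|_Z$, while the other nodes and the points $x_i\in Z$ together
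contribute~$b$. Therefore
$$
\deg L|_Z=0.
$$

Now let $N$ be either $L$ or $L^{-1}(-Y)$, and let $f\in H^0(C,N)$ satisfy
$f\eta=0$. Then $f$ vanishes on every component where $\eta\not\equiv0$, and
there is at least one such component. On each of the others $N$ has degree zero,
so $f$ vanishes there identically as soon as it vanishes at one point. Since $C$
is connected, $f=0$. Consequently the map
$$
\eta:H^i(C,L)\longrightarrow H^i(C,L\otimes\omega(Y))
$$
is injective for $i=0$ and, by Serre duality, surjective for $i=1$.

On the universal curve over $\cA^\circ$, consider the two-term complex
$L\stackrel{\eta}{\to}L\otimes\omega(Y)$, placed in degrees $-1$ and~$0$. Its
derived push-forward is a perfect complex of class~$V$, whose formation commutes
with base change. We have just seen that its fibers have cohomology in
degree~$0$ only. Hence it is a vector bundle, of rank $2g-2+m$. \hfill$\square$

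\subsection{Expressing the Chern classes via $\psi$-classes}

Put $K=c_1(\omega)$ and $\ell=c_1(L)=\sum a_TD_T$. For a line bundle~$N$
on~$\cC$, the Grothendieck--Riemann--Roch formula~\cite[\S5]{Mu} reads
$$
{\rm ch}(R\pi_*N)=\pi_*\Bigl(e^{c_1(N)}\Bigl(\frac K{e^K-1}+\nu\Bigr)\Bigr),
$$
where the class $\nu$ is pushed forward from the locus of nodes. The residue
trivializes $\omega^{\otimes2}$ on this locus, so $K$ restricts to zero there
and $K\nu=0$. Moreover, $L\otimes\omega(Y)$ is trivial along~$Y$. Hence
$$
{\rm ch}(V)=m+{\rm ch}\bigl(R\pi_*(L\otimes\omega)-R\pi_*L\bigr)
=m+\pi_*(Ke^\ell),
$$
that is,
$$
c(V)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}}k\,\pi_*(K\ell^k).
$$

The right-hand side is evaluated by three rules.
\begin{itemize}
\item $D_TD_S=0$ unless $T$ and $S$ are comparable, since tails with a common
point are nested.
\item $KD_TD_S=KD_T\,\pi^*\delta_S$ if $T\le S$. If $S$ is not a leg, this
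follows from~(\ref{pull}), because $D_T\cap D'_S$ is empty for $T<S$ and consists
of nodes for $T=S$. If $S$ is a leg, then $T=S$, and this is the
self-intersection formula for a section.
\item $\pi_*(KD_T)=(2h-1)\delta_T$ for $T=(h,I)$. Indeed, $\omega$ has degree
$2h-1$ on a tail of genus~$h$, while for a leg both sides equal~$\psi_{x_i}$.
\end{itemize}
Applying them with $T$ the smallest type in each monomial of $\ell^k$, we get
\begin{equation}\label{chern}
c(V)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}}k\sum_{T_1,\dots,T_k}
\bigl(2\min_j h_j-1\bigr)\prod_{j=1}^ka_{T_j}\delta_{T_j},
\end{equation}
where the inner sum is over all sequences of pairwise comparable types
$T_j=(h_j,I_j)$, repetitions allowed. The legs alone give
$\prod_i(1-a_i\psi_{x_i})^{-1}$. We now show that the remaining terms amount to
a change of variables.

It is convenient to record the genus by a variable~$\eps$. Set
$$
F_{e_1\dots e_m}=\sum_{g,s\ge0}\frac{\eps^g}{s!}\sum_{d_1,\dots,d_s}
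\langle\tau_{e_1}\dots\tau_{e_m}\tau_{d_1}\dots\tau_{d_s}\rangle_g\,
t_{d_1}\dots t_{d_s}.
$$
For $\eps=1$ this is $\p^mF/\p t_{e_1}\dots\p t_{e_m}$. Give every variable
degree one, and let $\Lambda$ be the ring of those series in
$\eps,t_0,t_1,\dots$ whose homogeneous parts are polynomials. By the dimension
constraint, $F_{e_1\dots e_m}\in\Lambda$.

\begin{theorem}\label{sub}
There is an injective ring homomorphism
$\sigma:\Lambda\to\Q[[\eps,p_1,p_2,\dots]]$, with $\sigma(\eps)=\eps$, such that
for all $m\ge2$ and $e_1,\dots,e_m\ge0$
\begin{equation}\label{main}
\sigma(F_{e_1\dots e_m})=\sum_{g,n}\frac{\eps^g}{n!}\sum_{a_1,\dots,a_n\ge1}
p_{a_1}\dots p_{a_n}\int_{\ocM_{g;m+n}}c(V)\,
\psi_{y_1}^{e_1}\dots\psi_{y_m}^{e_m}.
\end{equation}
\end{theorem}

{\bf Proof.} We sort the terms of~(\ref{chern}) by their maximal tails. Let
$\Phi$ be the right-hand side of~(\ref{chern}), regarded as a power series in
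independent variables~$\delta_S$. For a type $T=(h,I)$, let $\Phi_T$ be obtained
from~$\Phi$ by keeping the variables $\delta_S$ with $S\le T$ and setting the
others to zero. This series depends only on~$h$ and on $a_I=(a_i)_{i\in I}$. Put
$$
\Psi_T=\begin{cases}
\Phi_T=(1+a_T\delta_T)^{-1}&\text{if $T$ is a leg,}\\[2pt]
\Phi_T-\Phi_T|_{\delta_T=0}&\text{otherwise.}
\end{cases}
$$
We claim that
\begin{equation}\label{split}
c(V)=\sum_{\{T_1,\dots,T_s\}}\Psi_{T_1}\dots\Psi_{T_s},
\end{equation}
where the sum is over the sets of types $T_j=(h_j,I_j)$ with
$I_1\sqcup\dots\sqcup I_s=\{1,\dots,n\}$.

Indeed, a monomial in the $\delta_S$ vanishes on~$M$ unless any two of its types
are comparable or have disjoint sets~$I$. Take a monomial with this property,
add all the legs to its types, and let $T_1,\dots,T_s$ be the maximal elements.
Their sets $I_j$ partition $\{1,\dots,n\}$, and the monomial can occur only in
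the corresponding summand of~(\ref{split}). Types lying below different $T_j$ are
incomparable, so setting all other variables to zero turns $\Phi$ into
$\Phi_{T_1}\dots\Phi_{T_s}$. The monomial is divisible by each $\delta_{T_j}$
for which $T_j$ is not a leg. It therefore has the same coefficient in~$\Phi$ as
in $\Psi_{T_1}\dots\Psi_{T_s}$, which proves~(\ref{split}).

In a summand of~(\ref{split}), factor out the product of the $\delta_{T_j}$ over
those $T_j$ that are not legs. This product is the class of the boundary stratum
$$
\ocM_{g_0;m+s}\times\prod_{T_j\text{ not a leg}}\ocM_{h_j;|I_j|+1},
\qquad g_0=g-\sum h_j,
$$
and is zero if $g_0<0$. Let $z_1,\dots,z_s$ be the $\psi$-classes of the last
$s$ points on the first factor. If $T_j$ is a leg, then $\delta_{T_j}$ restricts
to~$-z_j$. Otherwise it restricts to $-z_j-\psi_*$, where $*$ is the attaching
point on the tail, and each $\delta_S$ with $S<T_j$ restricts to the class of
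the same name on $\ocM_{h_j;|I_j|+1}$, with $*$ playing the role of the
points~$y$.

Accordingly, define numbers $P_{h,d}(a_I)$ by $P_{0,d}(a)=a^d$ for a leg, and by
$$
\sum_{d\ge0}P_{h,d}(a_I)\,z^d=\int_{\ocM_{h;|I|+1}}
\frac{\Psi_T}{\delta_T}\Big|_{\delta_T=-z-\psi_*}
$$
for every other type $T=(h,I)$; the division is performed in the ring of power
series. These numbers are symmetric in the~$a_i$, $i\in I$, and do not depend on
$g$, $m$ or the remaining weights. Integrating~(\ref{split}) gives
$$
\int_Mc(V)\prod_{j=1}^m\psi_{y_j}^{e_j}=
\sum_{\{T_1,\dots,T_s\}}\ \sum_{d_1,\dots,d_s}
\langle\tau_{e_1}\dots\tau_{e_m}\tau_{d_1}\dots\tau_{d_s}\rangle_{g_0}
\prod_{j=1}^sP_{h_j,d_j}(a_{I_j}).
$$
By the rule for composing exponential generating functions, this is
exactly~(\ref{main}) for the substitution
$$
\sigma(t_d)=\sum_{h\ge0,\ n\ge1}\frac{\eps^h}{n!}\sum_{a_1,\dots,a_n}
P_{h,d}(a_1,\dots,a_n)\,p_{a_1}\dots p_{a_n}
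=\sum_{a\ge1}a^dp_a+(\text{degree}\ge2).
$$

It remains to prove injectivity. Let $Q(\eps,t_0,\dots,t_r)$ be the lowest
homogeneous part of a nonzero element of~$\Lambda$. The part of the same degree
in its image is $Q(\eps,\sum p_a,\dots,\sum a^rp_a)$. This is nonzero, because the
Vandermonde matrix $(a^d)$, $1\le a\le r+1$, $0\le d\le r$, is invertible.
\hfill$\square$

\subsection{Deriving the KdV equation}

The integral in~(\ref{main}) involves only the class $c_k(V)$ with
$k=3g-3+m+n-\sum e_j$. By Theorem~\ref{van}, it vanishes unless
\begin{equation}\label{bound}
g+n\le1+e_1+\dots+e_m.
\end{equation}
We apply this to $F_{00}$, $F_{0000}$ and $F_{01}$. For $n=0$ we have $c(V)=1$,
while $k\ne0$ in all three cases. So only terms with $n\ge1$ contribute.

For $F_{00}$ and $F_{0000}$ this leaves $(g,n)=(0,1)$. Here
$c(V)=(1-a\psi)^{-1}$, where $a=a_1$ and $\psi=\psi_{x_1}$. The two integrals are
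$\langle\tau_0^3\rangle_0=1$ and $a^2\langle\tau_0^4\tau_2\rangle_0=a^2$.

For $F_{01}$ three pairs $(g,n)$ remain. The pair $(0,1)$ gives zero, since
$k=-1$. The pair $(0,2)$ has $k=0$ and gives $\langle\tau_0^3\tau_1\rangle_0=1$.
For the pair $(1,1)$ we have $k=2$, and the only types are the leg and
$T=(1,\{1\})$. With $\delta=\delta_T$, formula~(\ref{chern}) becomes
$$
c(V)=\frac{(1+a\delta)^2}{1-a(\psi-\delta)},\qquad\text{so}\qquad
c_2(V)=a^2\bigl((\psi-\delta)+\delta\bigr)^2=a^2\psi^2.
$$
The integral is $a^2\langle\tau_0\tau_1\tau_2\rangle_1=a^2/12$.

Altogether,
$$
\sigma(F_{00})=\sum_ap_a,\qquad
\sigma(F_{0000})=\sum_aa^2p_a,
$$
$$
\sigma(F_{01})=\frac12\Bigl(\sum_ap_a\Bigr)^2+\frac\eps{12}\sum_aa^2p_a.
$$
Since $\sigma$ is injective, $F_{01}=\frac12F_{00}^2+\frac\eps{12}F_{0000}$. Each
monomial in the $t_d$ occurs here with finitely many powers of~$\eps$, so we may
set $\eps=1$:
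$$
\frac{\p^2F}{\p t_0\p t_1}=\frac12U^2+\frac1{12}\frac{\p^2U}{\p t_0^2}.
$$
The $t_0$-derivative of this identity is~(\ref{KdV}), and Witten's conjecture
follows. \hfill$\square$

\section{Loose ends}

Nothing in this section is used in the proof.

\subsection{A check in genus two}

Take $g=2$, $m=2$, $n=1$, $a_1=1$, and write $\psi=\psi_{x_1}$,
$\delta_h=\delta_{(h,\{1\})}$. Formula~(\ref{chern}) gives
$$
c(V)=\frac{(1+\delta_1+\delta_2)^2(1+\delta_2)^2}{1-(\psi-\delta_1-\delta_2)},
$$
and Theorem~\ref{van} asserts that on $\ocM_{2;3}$
$$
c_5(V)=\psi^2(\psi-\delta_1)^2(\psi-\delta_1-\delta_2)=0.
$$
Multiply by $\psi_{y_1}$, which annihilates $\delta_2$, and integrate. On
$\delta_1=\ocM_{1;3}\times\ocM_{1;2}$ the class $\psi^2$ already has top degree
on the second factor, so the result is
$$
\langle\tau_0\tau_1\tau_5\rangle_2=
\langle\tau_0\tau_1\tau_2\rangle_1\langle\tau_0\tau_2\rangle_1=\frac1{288}.
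$$
By the string and dilaton equations, the left-hand side is
$4\langle\tau_4\rangle_2$. We recover the known value
$\langle\tau_4\rangle_2=1/1152$.

\subsection{The higher flows}

As in~\cite{BS}, the degree bound also shows that every flow is polynomial.
The computation made for $F_{0000}$ works for any number of zero indices. It
shows that $\sigma$ takes the $j$th $t_0$-derivative of $F_{00}$ to
$\sum a^jp_a$, plus~$1$ when $j=1$. On the other hand, by~(\ref{bound}) only
finitely many pairs $(g,n)$ contribute to $\sigma(F_{e_1e_2})$, and
by~(\ref{chern}) each integral is a polynomial in $a_1,\dots,a_n$. So
$\sigma(F_{e_1e_2})$ is a polynomial in~$\eps$ and the sums $\sum a^jp_a$.
By injectivity, every second derivative of~$F$ is a polynomial in~$U$ and its
$t_0$-derivatives, and~(\ref{main}) is a formula for this polynomial.

\end{document}
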